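\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[Differentiation along Lipschitz distributions]{Differentiation of integrals along Lipschitz distributions of transversal $k$-planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Zygmund's differentiation conjecture, together with its weak-type $(2,2)$ maximal inequality, for every Lipschitz distribution of complex hyperplanes in $\C^n$. The same holds for Lipschitz distributions of any codimension whose planes are uniformly transversal to one another. No curvature is assumed. The proof is geometric and self-contained.
\end{abstract}

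\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper is about averages over small discs lying in the planes of a distribution $\D$ of $k$-planes in $\R^N$. We suppose that $\D$ is Lipschitz, and ask whether
\begin{equation}\label{eq:zyg}
\lim_{r\to0}\ \fint_{v\in\D_x,\ |v|<r} f(x+v)\,dv=f(x)\quad\text{for almost every $x$}
\end{equation}
whenever $f\in L^2$. For $k=1$ and $N=2$ this is the conjecture of Zygmund.

Our starting point is the algebra of pseudodifferential operators that Stein and Yung \cite{SY} attach to an arbitrary smooth distribution. Their $L^p$ theory rests on a strong maximal function, formed with plates of length $r$ along $\D_x$ and of thickness $h$, where $r^2\le h\le r$. In that range two plates of the same dimensions that meet are comparable, whatever the curvature of $\D$. For thinner plates this is false, and the limiting case $h=0$ is the question \eqref{eq:zyg}.

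Earlier results on thin plates have mostly used curvature or analyticity; see Stein--Wainger \cite{SW}, Bourgain \cite{Bo}, Christ--Nagel--Stein--Wainger \cite{CNSW} and Stein--Street \cite{SS}. For Lipschitz fields in the plane, Lacey and Li \cite{LL1,LL2} formulated the weak-type $(2,2)$ conjecture, and proved such a bound for rectangles whose direction is taken by the field on a fixed proportion of their area. For planar fields of one variable see Bateman \cite{Ba} and Bateman--Thiele \cite{BT}. The planar problems were settled very recently: Stein's conjecture on the Hilbert transform in \cite{O}, and the $L^2$ form of Zygmund's conjecture in \cite{Z}, which is the work closest to ours. For the questions in higher dimensions see \cite{BDPR} and the survey \cite{DP}.

The planar theorem passes to real hyperplanes, since these cut a fixed family of parallel $2$-planes in lines. That reduction is lost in codimension two. For example, a real $2$-plane in $\C^2$ meets at most a one-parameter family of the complex lines through the origin. To our knowledge, \eqref{eq:zyg} has been open for fields of complex lines in $\C^2$, even for $C^\infty$ fields.

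Our main result, Theorem~\ref{thm:main}, is that the maximal function attached to \eqref{eq:zyg} is of weak type $(2,2)$ whenever any two distinct planes of $\D$ are transversal, in a uniform sense. The hypothesis concerns only the set of planes that occur, and not the way they vary from point to point. It is automatic for complex hyperplanes in $\C^n$ and for quaternionic hyperplanes, and there are examples in every codimension. It follows that \eqref{eq:zyg} holds for all such distributions, even if they are only of class $W^{1,1}$ or $BV$. In particular it holds along the complex tangent spaces of the level sets of any $C^{1,1}$ function without critical points, with no condition on the Levi form. For the same Lipschitz distributions and $p>2$, the restriction $h\ge r^2$ can be removed from the strong maximal function.

The proof uses a covering lemma, in the manner of C\'ordoba and Fefferman \cite{CF}. We select discs, from large to small, so that the smaller ones have bounded multiplicity, on average, along every plane of the distribution. The discs that cross a given plane at one dyadic angle can be controlled by an idea of Lacey and Li \cite{LL1}. The difficulty is the sum over infinitely many angles. We overcome it by building two weights into the selection, and then showing that the best constant satisfies an inequality of the form $W\le C+W/2$.

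Transversality forces $k\ge N/2$ unless $\D$ is constant, so the problem for line fields in $\R^3$ is not solved here. Nor do we treat $p<2$ or singular integrals. We claim nothing new in codimension one. The full text of \cite{Z} was not available to us, so we do not compare the methods, and nothing from \cite{O} or \cite{Z} is used below.

\section{Geometric preliminaries}

\subsection{Assumptions on $\D$}\label{sub:assump}

Write $N=k+m$, with $k,m\ge1$. For $k$-dimensional subspaces $V,V'$ of $\R^N$, let $\pi_V$ be the orthogonal projection onto $V$, and put
$$
|V-V'|=\|\pi_V-\pi_{V'}\|=\sup\{|\pi_V\xi|\colon \xi\perp V',\ |\xi|=1\}.
$$
A set $\G$ of such subspaces is \textbf{$\kappa$-transversal}, where $\kappa>0$, if
\begin{equation}\label{eq:trans}
|\pi_V\xi|\ge\kappa\,|V-V'|\,|\xi|\quad\text{for all $V,V'\in\G$ and all $\xi\perp V'$}.
\end{equation}
This is a uniform version of the condition that $V+V'=\R^N$ whenever $V\ne V'$.

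For an $m\times k$ matrix $A$, let $V_A=\{(t,At)\colon t\in\R^k\}$. The vectors orthogonal to $V_B$ are the $\xi=(-B^T\eta,\eta)$, and $\xi\cdot(t,At)=(A-B)^T\eta\cdot t$. Hence, if $\|A\|,\|B\|\le1$, then
\begin{equation}\label{eq:chart}
\tfrac12\|A-B\|\le|V_A-V_B|\le\|A-B\|,
\end{equation}
and \eqref{eq:trans} is equivalent, up to a factor $2$ in $\kappa$, to
\begin{equation}\label{eq:transmat}
|(A-B)^T\eta|\ge\kappa\,\|A-B\|\,|\eta|\quad\text{for all $\eta\in\R^m$}.
\end{equation}

\subsection{Examples}\label{sub:ex}

(a) The set of all complex hyperplanes in $\C^n$ is $1$-transversal. Indeed the orthogonal complement of $V'$ is a complex line and $\pi_V$ is complex linear, so $|\pi_V\xi|$ is the same for all unit vectors $\xi\perp V'$. The same argument applies to real and to quaternionic hyperplanes.

(b) Let $\G$ be a $C^1$ submanifold of the Grassmannian. Suppose that each nonzero tangent vector to $\G$, regarded as a linear map $V\to V^\perp$, is surjective. Then each point of $\G$ has a neighborhood in $\G$ that is $\kappa$-transversal for some $\kappa$. To see this, note that in a chart the normalized differences $(A-B)/\|A-B\|$ of nearby points of $\G$ are close to unit tangent vectors, so that \eqref{eq:transmat} follows by compactness.

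For every $k\ge m$ there is such a submanifold of dimension $k-m+1$. It consists of the $V_A$ for which the rows of $A$ are the coefficient vectors of $a(X),Xa(X),\dots,X^{m-1}a(X)$, with $a$ a real polynomial of degree at most $k-m$.

\subsection{Fields of graphs}\label{sub:graphs}

We carry out the proof in a setting that also allows curved surfaces. Here $\R^k$ has the maximum norm, $\R^m$ has the Euclidean norm, and $Q_0=[0,1)^k$. A \emph{cube} is a dyadic subcube $J$ of $Q_0$. It is of generation $j$ if its side $\ell(J)$ equals $2^{-j}$, and $Q_j(s)$ is the cube of generation $j$ that contains $s$. We write
$$
\nu_J(S)=|S\cap J|/|J|.
$$
All sets and functions are taken to be Borel.

A \textbf{field of graphs} assigns to each $x=(s,z)\in Q_0\times\R^m$ a Lipschitz map $\gamma_x\colon Q_0\to\R^m$ with $\gamma_x(s)=z$, in such a way that $\gamma_x(t)$ is Borel in $(x,t)$. Let $d(x,x')$ be the Lipschitz constant of $\gamma_x-\gamma_{x'}$. It plays the part of the angle between two graphs, and it obeys the triangle inequality. We fix a set $F\subset Q_0\times\R^m$ and make two assumptions.

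\begin{enumerate}
\item[(A1)] $d\big((s,z),(s,z')\big)\le|z-z'|/100$ for all $s,z,z'$.
\item[(A2)] If $x,x'\in F$ and $d(x,x')>0$, then for every cube $J$ and every $\ep>0$,
$$
\nu_J\{t\colon|\gamma_x(t)-\gamma_{x'}(t)|\le\ep\}\le K\Big(\frac{\ep}{\ell(J)\,d(x,x')}\Big)^m .
$$
\end{enumerate}
No regularity in $s$ is required. In statements about fields of graphs, $C$ denotes a constant that depends only on $k$, $m$ and $K$.

Put $\Phi_{s,t}(z)=\gamma_{(s,z)}(t)$. By (A1), $\Phi_{s,t}$ differs from the identity by a map with Lipschitz constant at most $1/100$. So it is a bijection of $\R^m$, and both it and its inverse have Lipschitz constant at most $2$.

\subsection{Angles along a graph}

For $x\in Q_0\times\R^m$ and $t\in Q_0$, let
$$
\delta_x(t)=d\big(x,(t,\gamma_x(t))\big).
$$
This is the angle between the graph of $\gamma_x$ and the field, at the point of that graph above $t$. For $n\in\mathbb Z$ put
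$$
D_n(x)=\{t\colon\delta_x(t)\le2^n\},\qquad E_n(x)=D_n(x)\setminus D_{n-1}(x).
$$
We call $x'=(s,z)$ an \textbf{$n$-neighbor} of $x$ if $s\in E_n(x)$ and $|z-\gamma_x(s)|\le2^{n+1}$.

\begin{lemma}\label{lem:nbr}
Let $x'$ be an $n$-neighbor of $x$, and write $D_r=D_r(x)$, $D_r'=D_r(x')$. Then
\begin{enumerate}[(a)]
\item $0.48\cdot2^n\le d(x,x')\le1.02\cdot2^n$;
\item $|\delta_{x'}(t)-\delta_x(t)|\le1.1\cdot2^n$ for all $t\in Q_0$;
\item $D_{n-3}\subset D'_{n+1}$ and $D'_{n-2}\subset D_{n+1}\setminus D_{n-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x'=(s,z)$ and $y=(s,\gamma_x(s))$. Then $2^{n-1}<d(x,y)\le2^n$, and $d(y,x')\le0.02\cdot2^n$ by (A1). This gives (a), and hence $|\gamma_x-\gamma_{x'}|\le4\cdot2^n$ on $Q_0$. By (A1) again,
$$
d\big((t,\gamma_x(t)),(t,\gamma_{x'}(t))\big)\le0.04\cdot2^n .
$$
The triangle inequality now gives (b), and also $\delta_x(t)+\delta_{x'}(t)\ge0.44\cdot2^n$. The last inequality shows that $D_{n-3}$ and $D'_{n-2}$ are disjoint. The rest of (c) follows from (b).
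\end{proof}

Given $x$ and $s,t\in Q_0$, there is exactly one point above $s$ whose graph meets that of $x$ above $t$. We denote it by
$$
x_{s,t}=(s,\zeta(s,t)),\qquad \zeta(s,t)=\Phi_{s,t}^{-1}(\gamma_x(t)).
$$
The next lemma is the only place where (A2) is used.

\begin{lemma}\label{lem:cross}
Let $x\in F$.
\begin{enumerate}[(a)]
\item We have $|\zeta(s,t)-\gamma_x(s)|\le2\,\delta_x(s)\,|s-t|$. In particular, if $s\in E_n(x)$, then $x_{s,t}$ is an $n$-neighbor of $x$.
\item If $s\in E_n(x)$, if $J$ is any cube, and if $\{s\}\times Z\subset F$, then
$$
\nu_J\{t\colon\zeta(s,t)\in Z\}\le C\,\frac{|Z|}{(2^n\ell(J))^m}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
With $y=(s,\gamma_x(s))$ we have
$$
|\Phi_{s,t}(\zeta(s,t))-\Phi_{s,t}(\gamma_x(s))|=|\gamma_x(t)-\gamma_y(t)|\le\delta_x(s)|s-t|,
$$
which proves (a). In (b) we may therefore suppose that $(s,z)$ is an $n$-neighbor of $x$ for each $z\in Z$. For such a $z$, the inequality $|\zeta(s,t)-z|\le\ep$ implies $|\gamma_x(t)-\gamma_{(s,z)}(t)|\le2\ep$. By (A2) and Lemma~\ref{lem:nbr}(a), these $t$ form a set of $\nu_J$-measure at most $C(\ep/(2^n\ell(J)))^m$. Finally, for any $\eta>0$ we can cover $Z$ by countably many balls centered on $Z$ whose total volume is at most $C|Z|+\eta$.
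\end{proof}

\section{The maximal function}

\subsection{Main theorems}

\begin{thm}\label{thm:main}
Let $\D$ be a distribution of $k$-planes defined on a Borel set $F\subset\R^N$. Suppose that $|\D_x-\D_y|\le L|x-y|$ on $F$, where $L>0$, and that $\{\D_x\colon x\in F\}$ is $\kappa$-transversal. For $x\in F$ put
$$
\M f(x)=\sup_{0<r<c/L}\ \fint_{v\in\D_x,\ |v|<r}|f(x+v)|\,dv,
$$
where $c=c(N)>0$ is small enough. Then for all $\lambda>0$,
$$
|\{x\in F\colon\M f(x)>\lambda\}|\le C(N,\kappa)\,\lambda^{-2}\|f\|_{L^2(\R^N)}^2 .
$$
Consequently $\M$ maps $L^p(\R^N)$ to $L^p(F)$ for $2<p\le\infty$.
\end{thm}

This is a consequence of the corresponding theorem for graphs. For a field of graphs and $x=(s,z)$, put
$$
A_jf(x)=\fint_{Q_j(s)}f(t,\gamma_x(t))\,dt .
$$

\begin{thm}\label{thm:graphs}
Under (A1) and (A2),
$$
\big|\{x\in F\colon\sup_{j\ge0}A_j|f|(x)>\lambda\}\big|\le C\lambda^{-2}\|f\|^2_{L^2(Q_0\times\R^m)} .
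$$
\end{thm}

Theorem~\ref{thm:graphs} in turn rests on a covering theorem. Given sets $G_j\subset Q_0\times\R^m$, we measure the multiplicity of the pieces of graph of size $2^{-j}$ that issue from $G_j$ by
\begin{equation}\label{eq:rho}
\rho_j(t,y)=\fint_{Q_j(t)}\mathbf 1_{G_j}\big(s,\Phi_{s,t}^{-1}(y)\big)\,ds .
\end{equation}

\begin{thm}\label{thm:cover}
Assume (A1) and (A2). Let $\Omega_0,\dots,\Omega_{j_*}$ be disjoint subsets of $F$ of finite measure. Then there are sets $G_j\subset\Omega_j$ such that
\begin{enumerate}[(a)]
\item $\sum_j|\Omega_j|\le C\sum_j|G_j|$;
\item for every $x\in F$ and every cube $I$, of generation $i$ say,
$$
\fint_I\ \sum_{j\ge i}\rho_j(t,\gamma_x(t))\,dt\le C .
$$
\end{enumerate}
\end{thm}

We first deduce Theorems~\ref{thm:graphs} and~\ref{thm:main}. Theorem~\ref{thm:cover} is proved in Sections~\ref{sec:select} and~\ref{sec:along}.

\subsection{Reduction to the covering theorem}

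\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Let $f\ge0$, and fix $j_*$ and $R$. For $j\le j_*$, let $\Omega_j$ be the set of $x=(s,z)\in F$ with $|z|\le R$ for which $j$ is the first index with $A_jf(x)>\lambda$. Take $G_j$ from Theorem~\ref{thm:cover}, and put $\rho=\sum_j\rho_j$ and $\mu=\sum_j|G_j|$. The change of variables $y=\Phi_{s,t}(z)$ shows that, for every $g\ge0$,
\begin{equation}\label{eq:dual}
2^{-m}\int g\,\rho_j\le\int_{G_j}A_jg\le2^m\int g\,\rho_j .
\end{equation}
By \eqref{eq:dual} and Theorem~\ref{thm:cover}(b),
$$
\int\rho^2\le2\sum_i\int\rho_i\sum_{j\ge i}\rho_j\le C\sum_i\int_{G_i}A_i\Big(\sum_{j\ge i}\rho_j\Big)\le C\mu .
$$
Therefore
$$
\lambda\mu\le\sum_j\int_{G_j}A_jf\le C\int f\rho\le C\|f\|_2\,\mu^{1/2},
$$
and so $\sum_j|\Omega_j|\le C\mu\le C\lambda^{-2}\|f\|_2^2$. Now let $j_*$ and $R$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
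By a dilation we may assume that $L$ equals a small constant $\ep_0=\ep_0(N)$. We take $c=\ep_0/6$, so that the radii satisfy $r<1/6$. Cover $\R^N$ by unit balls whose doubles have bounded overlap. It is enough to prove the inequality on $F\cap B$ for one such ball $B$, since only the values of $f$ on $2B$ matter there.

Rotate so that $\D=\R^k\times\{0\}$ at some point of $F\cap B$. Then $\D_x=V_{u(x)}$ on $F\cap B$, with $\|u\|\le1$, and $u$ has Lipschitz constant at most $2\ep_0$ by \eqref{eq:chart}. Extend each entry of $u$ to $\R^N$ with the same Lipschitz bound, and put
$$
\gamma_x(t)=z+u(x)(t-s),\qquad x=(s,z).
$$
Then $d(x,x')$ is comparable to $\|u(x)-u(x')\|$, so (A1) holds if $\ep_0$ is small. Let $x,x'\in F\cap B$, with $A=u(x)-u(x')\ne0$. By \eqref{eq:transmat}, the set where $|\gamma_x-\gamma_{x'}|\le\ep$ lies within distance $2\ep/(\kappa\|A\|)$ of an affine subspace of $\R^k$ of codimension $m$. This gives (A2) on $F\cap B$, with $K=C(N)\kappa^{-m}$. The same is true with any translate of $Q_0$ in place of $Q_0$.

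Consider the translates of the dyadic grid of $\R^k$ by the vectors of $\{0,1/3\}^k$. If $j\ge0$ and $2r<2^{-j}/3$, then $s+[-r,r]^k$ is contained in a cube of side $2^{-j}$ of one of these grids. For $r<1/6$ we may choose such a $j$ with $2^{-j}\le12r$. Hence, on $F\cap B$, $\M f$ is at most a constant times the sum over the $2^k$ grids of the functions $\sup_jA_j|f|$. It remains to apply Theorem~\ref{thm:graphs} on each unit cube of each grid. The $L^p$ bounds follow by interpolation with $L^\infty$.
\end{proof}

\section{The selection}\label{sec:select}

We now begin the proof of Theorem~\ref{thm:cover}. For $j>j_*$ we put $\Omega_j=G_j=\emptyset$.

\subsection{Two weights}

Let $x=(s,z)\in\Omega_j$. The first weight is large at those $t\in Q_j(s)$ where the angle $\delta_x(t)$ is unusually small:
$$
\omega(x,t)=\Big(\nu_{Q_j(s)}\{t'\colon\delta_x(t')\le\delta_x(t)\}\Big)^{-1/2}.
$$
For each $a\in(0,1)$, the quantity in parentheses is at most $a$ only on a set of $t$ of relative measure at most $a$. Hence
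\begin{equation}\label{eq:omega}
\fint_{Q_j(s)}\omega(x,t)\,dt\le2 .
\end{equation}

The second weight picks out the angles at which the sets $D_r(x)$ pass a given density. Let $q\in\{2^{-1},2^{-2},\dots\}$. We call an integer $r$ a \textbf{$q$-level of $x$ on the cube $J$} if
\begin{equation}\label{eq:level}
\nu_J(D_{r-2}(x))<q\qquad\text{and}\qquad\nu_J(D_{r+1}(x))\ge2q .
\end{equation}
There are at most three of these on each cube. Go through the cubes
$$
Q_j(s),\ Q_{j-1}(s),\ \dots,\ Q_0
$$
in this order, and list the $q$-levels of $x$ in order of first appearance, without repetition, breaking ties by size. Let $l_q(x,r)\in\{1,2,\dots\}$ be the position of $r$ in the list, with $l_q(x,r)=\infty$ if $r$ does not appear. (This is the move-to-front ranking used in data compression \cite{BSTW}.) Put
$$
w_r(x)=\sum_q q^{1/10}\,l_q(x,r)^{-2}.
$$
Then
\begin{equation}\label{eq:w}
\sum_{r\in\mathbb Z}w_r(x)\le C .
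\end{equation}

\subsection{The sets $G_j$}

For $g\ge0$ define the vertical averages and the vertical maximal function by
$$
P_Rg(s,z)=\fint_{|y-z|\le R}g(s,y)\,dy,\qquad P_*g=\sup_{R>0}P_Rg .
$$
We choose the $G_j$ by induction on $j$. Once $G_l$ is known, define a weighted version of \eqref{eq:rho},
$$
\tilde\rho_l(t,y)=\fint_{Q_l(t)}\mathbf 1_{G_l}(x')\,\omega(x',t)\,ds,\qquad\text{where } x'=\big(s,\Phi_{s,t}^{-1}(y)\big),
$$
and also
$$
\psi_l=\sum_{r\in\mathbb Z}P_{2^{r+2-l}}\big(w_r\mathbf 1_{G_l}\big).
$$
Then $G_j$ is the set of $x\in\Omega_j$ that satisfy both
\begin{equation}\label{eq:sel1}
P_*\Big(\sum_{l<j}\tilde\rho_l\Big)(x)\le1
\end{equation}
and
\begin{equation}\label{eq:sel2}
\sum_{l<j}\psi_l(x)\le1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cover}(a)]
By a change of variables and \eqref{eq:omega}, $\int\tilde\rho_l\le C|G_l|$. By \eqref{eq:w}, $\int\psi_l\le C|G_l|$. The sets $\Omega_j\setminus G_j$ are disjoint, and they lie in
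$$
\Big\{P_*\Big(\sum_l\tilde\rho_l\Big)>1\Big\}\cup\Big\{\sum_l\psi_l>1\Big\}.
$$
This set has measure at most $C\sum_l|G_l|$, by the Hardy--Littlewood inequality on each vertical fiber and by Chebyshev's inequality.
\end{proof}

\section{The multiplicity along a graph}\label{sec:along}

Fix $x\in F$, and write $\gamma$, $\delta$, $D_n$, $E_n$ for the objects attached to $x$. If $J$ is a cube of generation $j$, and $t\in J$, then
$$
\rho_j(t,\gamma(t))=\fint_J\mathbf 1_{G_j}(x_{s,t})\,ds .
$$
We split this integral according to the size of $\delta(s)$. Put
$$
\rho_{J,n}(t)=\frac{\mathbf 1_J(t)}{|J|}\int_{J\cap E_n}\mathbf 1_{G_j}(x_{s,t})\,ds,\qquad\sigma(J,n)=\int\rho_{J,n}(t)\,dt .
$$
Trivially,
\begin{equation}\label{eq:triv}
\rho_{J,n}\le\nu_J(E_n),\qquad\sigma(J,n)\le|J\cap E_n| .
\end{equation}
If $\delta(s)=0$, then $x_{s,t}=(s,\gamma(s))$ for all $t$, by Lemma~\ref{lem:cross}(a), and this point lies in at most one $G_j$. So for a cube $I$ of generation $i$,
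\begin{equation}\label{eq:goal}
\int_I\sum_{j\ge i}\rho_j(t,\gamma(t))\,dt\le|I|+\sum_{J\subset I}\sum_n\sigma(J,n).
\end{equation}
We give two ways of estimating parts of the last sum, one for each weight, and then combine them.

\subsection{A single angle}

The first lemma adapts the argument of Lacey and Li \cite{LL1} for rectangles that cross a given one at comparable angles. The factor $\beta^{1/2}$, which comes from the weight $\omega$, will be essential.

\begin{lemma}\label{lem:one}
Let $J_0$ be a cube, $n\in\mathbb Z$ and $0<\beta\le1$. Let $\mathcal J$ be the family of cubes $J\subset J_0$ with $\nu_J(D_{n+2})\le\beta$. Then
$$
\sum_{J\in\mathcal J}\sigma(J,n)\le C\beta^{1/2}|J_0| .
$$
\end{lemma}

\begin{proof}
Call a cube $H\subset J_0$ \emph{occupied} if it contains some $J\in\mathcal J$ with $\sigma(J,n)>0$. We claim that every occupied $H$ satisfies
\begin{equation}\label{eq:occ}
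\fint_H\ \sum_{J'\in\mathcal J,\ J'\supsetneq H}\rho_{J',n}\le C\beta^{1/2}.
\end{equation}

Take such a $J\subset H$, of generation $j$. Since $\sigma(J,n)>0$, Lemma~\ref{lem:cross}(a) provides a point $x^*=(s^*,z^*)\in G_j$ with
$$
s^*\in H\cap E_n,\qquad|z^*-\gamma(s^*)|\le2^{n+1}\ell(H).
$$
Let $B$ be the closed ball in $\R^m$ with center $z^*$ and radius $2^{n+2}\ell(H)$.

Let $J'\in\mathcal J$ contain $H$ strictly. Its generation $l$ is less than $j$. Suppose that $s\in J'\cap E_n$, that $t\in H$, and that the point $x'=x_{s,t}$ belongs to $G_l$. Then $x'$ is an $n$-neighbor of $x$, and $\gamma_{x'}(t)=\gamma(t)$. By Lemma~\ref{lem:nbr}(a), $|\gamma_{x'}(s^*)-\gamma(s^*)|\le2^{n+1}\ell(H)$, and so
$$
\Phi_{s,s^*}(\zeta(s,t))=\gamma_{x'}(s^*)\in B .
$$
By Lemma~\ref{lem:nbr}(b), $\delta_{x'}(s^*)\le2.1\cdot2^n$ and $\{\delta_{x'}\le2.1\cdot2^n\}\subset D_{n+2}$. Since $J'\in\mathcal J$, it follows that
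$$
\omega(x',s^*)\ge\beta^{-1/2}.
$$
Thus $\zeta(s,t)$ lies in $Z_s=\Phi_{s,s^*}^{-1}(Y_s)$, where $Y_s$ is the set of $y\in B$ for which the point $x''=(s,\Phi_{s,s^*}^{-1}(y))$ belongs to $G_l$ and has $\omega(x'',s^*)\ge\beta^{-1/2}$. Lemma~\ref{lem:cross}(b), applied to the cube $H$ and the set $Z_s$, gives
$$
\nu_H\{t\colon x_{s,t}\in G_l\}\le C\,|Y_s|/|B| .
$$
Integrating over $s\in J'\cap E_n$ and dividing by $|J'|$, we obtain
$$
\fint_H\rho_{J',n}\le C\beta^{1/2}\fint_B\tilde\rho_l(s^*,y)\,dy .
$$
There is at most one $J'$ in each generation $l<j$. So \eqref{eq:occ} follows from the selection rule \eqref{eq:sel1} at $x^*$.

If $J_0$ is not occupied, there is nothing to prove. Otherwise the maximal unoccupied cubes $H'\subset J_0$ partition $J_0$, since no cube of generation greater than $j_*$ is occupied. The parent $H$ of such an $H'$ is occupied. In $\int_{H'}\sum_{J\in\mathcal J}\rho_{J,n}$, the cubes $J\subset H'$ contribute nothing. The cube $H$, if it is in $\mathcal J$, contributes at most $\beta|H'|$ by \eqref{eq:triv}. The larger cubes contribute at most $C\beta^{1/2}2^k|H'|$ by \eqref{eq:occ}. Summing over $H'$ proves the lemma.
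\end{proof}

\subsection{Angles of large weight}

\begin{lemma}\label{lem:many}
Let $I$ be a cube, $n_0\in\mathbb Z$ and $\theta>0$. Let $\mathcal S$ be a set of pairs $(J,n)$ with $J\subset I$ and $n\le n_0$. Suppose that whenever $(J,n)\in\mathcal S$, with $J$ of generation $j$, we have $w_n(x')\ge\theta$ for every $n$-neighbor $x'$ of $x$ in $G_j\cap(J\times\R^m)$. Then
$$
\sum_{(J,n)\in\mathcal S}\sigma(J,n)\le C\theta^{-1}|I\cap D_{n_0}| .
$$
\end{lemma}

\begin{proof}
Fix $n$, and put $R_j=2^{n+1-j}$. If $s\in J\cap E_n$ and $t\in J$, then $|\zeta(s,t)-\gamma(s)|\le R_j$. Moreover every $(s,z)$ with $|z-\gamma(s)|\le R_j$ is an $n$-neighbor of $x$. So for $(J,n)\in\mathcal S$, Lemma~\ref{lem:cross}(b) gives
$$
\sigma(J,n)=\int_{J\cap E_n}\nu_J\{t\colon x_{s,t}\in G_j\}\,ds\le\frac C\theta\int_{J\cap E_n}P_{R_j}(w_n\mathbf 1_{G_j})(s,\gamma(s))\,ds .
$$
Since the $E_n$ are disjoint, it suffices to show that for every $s$,
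\begin{equation}\label{eq:vitali}
\sum_jP_{R_j}(w_n\mathbf 1_{G_j})(s,\gamma(s))\le C .
\end{equation}
Let $j$ be the last index whose term is not zero. There is then a point $x^*=(s,z^*)\in G_j$ with $|z^*-\gamma(s)|\le R_j$. For $l<j$, the ball of radius $R_l$ about $\gamma(s)$ lies in the ball of radius $2R_l=2^{n+2-l}$ about $z^*$. So the $l$-th term is at most $2^m\psi_l(x^*)$. These terms add up to at most $2^m$ by the selection rule \eqref{eq:sel2}, and the $j$-th term is bounded by \eqref{eq:w}.
\end{proof}

\subsection{The sum over all angles}

For $0<\alpha\le1$, let $W(\alpha)$ be the least nonnegative number such that
$$
\sum_{J\subset I}\ \sum_{n\le n_0}\sigma(J,n)\le W(\alpha)\,|I|
$$
for all $x\in F$, all cubes $I$ and all integers $n_0$ with $\nu_I(D_{n_0+2}(x))\le\alpha$. The function $W$ is nondecreasing, and \eqref{eq:triv} gives the a priori bound
\begin{equation}\label{eq:apriori}
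W(\alpha)\le(j_*+1)\,\alpha .
\end{equation}
In view of \eqref{eq:goal}, we must show that $W(1)\le C$.

\begin{lemma}\label{lem:rec}
Let $\alpha,\beta\in(0,1]$, $\Lambda\ge1$ and $q\in\{2^{-2},2^{-3},\dots\}$. Then
\begin{equation}\label{eq:rec}
W(\alpha)\le C\,\frac{\alpha\beta^{1/2}}{q}+C\,\frac{\alpha\Lambda^2}{q^{1/10}}+\Big(\frac\alpha\beta+\frac{5\alpha}{q\Lambda}\Big)W(1)+2W(3q).
\end{equation}
If $\beta=1$, the term $\alpha/\beta$ may be omitted.
\end{lemma}

\begin{proof}
Fix $x$, $I$ and $n_0$ such that the set $D=D_{n_0+2}$ has $\nu_I(D)\le\alpha$. Put
$$
E_n^*=D_{n+2}\setminus D_{n-3}.
$$
We say that an integer $n\le n_0$ is \emph{heavy} at a cube $J\subset I$ if $\nu_{J'}(E_n^*)\ge q$ for some cube $J'$ with $J\subset J'\subset I$. Let $U_n$ be the union of the cubes at which $n$ is heavy. Then $|U_n|\le|I\cap E_n^*|/q$. The sets $E_n^*$ with $n\le n_0$ lie in $D$, and no point belongs to more than five of them. Hence
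\begin{equation}\label{eq:pack}
\sum_{n\le n_0}|U_n|\le\frac{5\alpha}q\,|I| .
\end{equation}

\emph{Stopping cubes.} Consider the maximal cubes $H\subset I$ that have at least one of the following properties:
\begin{enumerate}
\item[(S1)] $\nu_H(D)>\beta$;
\item[(S2)] more than $\Lambda$ integers are heavy at $H$;
\item[(S3)] $\nu_H(D)<q$.
\end{enumerate}
Those with (S1) have total measure at most $\alpha|I|/\beta$, and there are none if $\beta=1$. Those with (S2) have total measure at most $5\alpha|I|/(q\Lambda)$, by \eqref{eq:pack}. In these two cases the cubes $J\subset H$ contribute at most $W(1)|H|$ to our sum. In case (S3) they contribute at most $W(q)|H|\le W(3q)|H|$.

From now on $J\subset I$ is not contained in any stopping cube. So (S1), (S2) and (S3) all fail for every cube between $J$ and $I$, inclusive. We divide the remaining pairs $(J,n)$ into three classes.

\emph{Class 1: $\nu_I(D_{n+2})<3q$.} If there are such $n\le n_0$, we use the largest one in the definition of $W(3q)$. This class contributes at most $W(3q)|I|$.

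\emph{Class 2: $n$ is heavy at $J$.} Since (S1) fails, $\nu_J(D_{n+2})\le\beta$. We apply Lemma~\ref{lem:one} to each maximal cube at which $n$ is heavy, and sum over $n$ by \eqref{eq:pack}. This class contributes at most $C\beta^{1/2}\alpha|I|/q$.

\emph{Class 3: all other pairs.} Here $\nu_I(D_{n+2})\ge3q$, and $\nu_{J'}(E_n^*)<q$ for every cube $J'$ between $J$ and $I$. Let $J$ have generation $j$, let $x'\in G_j\cap(J\times\R^m)$ be an $n$-neighbor of $x$, and write $D_r'=D_r(x')$. We claim that
\begin{equation}\label{eq:rank}
l_q(x',n)\le\Lambda+10 .
\end{equation}

By Lemma~\ref{lem:nbr}(c),
\begin{equation}\label{eq:light}
\nu_{J'}(D'_{n-2})\le\nu_{J'}(E_n^*)<q\quad\text{for }J\subset J'\subset I,
\end{equation}
and
$$
\nu_I(D'_{n+1})\ge\nu_I(D_{n-3})=\nu_I(D_{n+2})-\nu_I(E_n^*)\ge2q .
$$
So $n$ is a $q$-level of $x'$ on $I$. Its position in the list is therefore at most the number of integers $r$ that are $q$-levels of $x'$ on some cube $J'$ between $J$ and $I$.

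Let $r$ and $J'$ be such. By \eqref{eq:level} and \eqref{eq:light}, $r\ge n-2$. There are six values of $r$ with $n-2\le r\le n+3$. If $r\ge n+4$, then Lemma~\ref{lem:nbr}(b) gives $D_{r-3}\subset D'_{r-2}$ and $D'_{r+1}\subset D_{r+2}$, so that
$$
\nu_{J'}(D_{r-3})<q,\qquad\nu_{J'}(D_{r+2})\ge2q .
$$
Since (S3) fails for $J'$, the first inequality forces $r\le n_0+4$. The two together give $\nu_{J'}(E_r^*)\ge q$. Thus either $r$ is one of the four integers in $(n_0,n_0+4]$, or $r$ is heavy at $J$. Since (S2) fails for $J$, at most $\Lambda$ integers are heavy there. This proves \eqref{eq:rank}.

Lemma~\ref{lem:many} therefore applies to Class 3, with $\theta=q^{1/10}(\Lambda+10)^{-2}$. This class contributes at most $C\Lambda^2q^{-1/10}\alpha|I|$. Adding all the contributions, we get \eqref{eq:rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}(b)]
First let $\alpha\le1/2$. In Lemma~\ref{lem:rec} choose
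$$
\beta=\alpha^{1/2},\qquad\Lambda=\alpha^{-1/5},\qquad\tfrac16\alpha^{11/10}<q\le\tfrac13\alpha^{11/10}.
$$
The quantities $\alpha\beta^{1/2}/q$, $\alpha\Lambda^2/q^{1/10}$, $\alpha/\beta$ and $\alpha/(q\Lambda)$ are then bounded by constant multiples of $\alpha^{3/20}$, $\alpha^{49/100}$, $\alpha^{1/2}$ and $\alpha^{1/10}$, respectively. Hence
$$
W(\alpha)\le C_0\,\alpha^{1/10}\big(1+W(1)\big)+2W(\alpha^{11/10}),
$$
with $C_0=C_0(k,m,K)$. We iterate this along the sequence $\alpha_a=\alpha^{(11/10)^a}$. The remainder $2^aW(\alpha_a)$ tends to zero by \eqref{eq:apriori}, and so
\begin{equation}\label{eq:small}
W(\alpha)\le\eta(\alpha)\big(1+W(1)\big),\qquad\eta(\alpha)=C_0\sum_{a\ge0}2^a\alpha_a^{1/10}.
\end{equation}
The series converges, and $\eta(\alpha)\to0$ as $\alpha\to0$.

Now fix $q$, a power of $2$, so small that $3q\le1/2$ and $\eta(3q)\le1/8$. Apply Lemma~\ref{lem:rec} with $\alpha=\beta=1$ and $\Lambda=20/q$, and estimate $W(3q)$ by \eqref{eq:small}. The result is
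$$
W(1)\le C+\tfrac14W(1)+\tfrac14\big(1+W(1)\big).
$$
Since $W(1)$ is finite, it is bounded by a constant that depends only on $k$, $m$ and $K$. Letting $n_0\to\infty$ and using \eqref{eq:goal} completes the proof.
\end{proof}

\section{Applications}

\subsection{Differentiation}

Because the set $F$ in Theorem~\ref{thm:main} is arbitrary, much less than Lipschitz regularity is needed for convergence almost everywhere.

\begin{thm}\label{thm:diff}
Let $\G$ be a countable union of sets of $k$-planes, each of which is $\kappa$-transversal for some $\kappa>0$. Let $U\subset\R^N$ be open, and let $\D\colon U\to\G$ be approximately differentiable almost everywhere. (This holds if $x\mapsto\pi_{\D_x}$ is locally Lipschitz, or locally of class $W^{1,1}$ or $BV$.) Then for every $f\in L^2_{\mathrm{loc}}(U)$,
$$
\lim_{r\to0}\ \fint_{v\in\D_x,\ |v|<r}|f(x+v)-f(x)|\,dv=0\quad\text{for almost every $x\in U$}.
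$$
\end{thm}

\begin{proof}
The set on which a map is approximately differentiable is a countable union of sets on each of which the map is Lipschitz \cite[Theorem 3.1.8]{Fe}. Also, the closure of a $\kappa$-transversal set is $\kappa$-transversal. So, up to a null set, $U$ is a countable union of Borel sets $F$ to which Theorem~\ref{thm:main} applies. Fix one of them. The statement is local, so we may assume that $f\in L^2(\R^N)$.

For any continuous $g$ with compact support, the upper limit of the averages is at most $\M(f-g)+|f-g|$ on $F$. The set where it exceeds $\lambda$ therefore has measure at most $C\lambda^{-2}\|f-g\|_2^2$, which can be made arbitrarily small.
\end{proof}

Both families in Section~\ref{sub:ex} are admissible. In particular, if $v\colon\C^2\to\C^2$ is a Lipschitz field of unit vectors and $f\in L^2_{\mathrm{loc}}(\C^2)$, then
$$
\frac1{\pi r^2}\int_{\zeta\in\C,\ |\zeta|<r}f\big(x+\zeta v(x)\big)\,dA(\zeta)\longrightarrow f(x)\quad\text{almost everywhere, as $r\to0$}.
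$$
Likewise, let $\varrho$ be a real $C^{1,1}$ function without critical points on an open subset of $\C^n$. Then \eqref{eq:zyg} holds for $\D=\ker\partial\varrho$, the distribution of complex tangent spaces to the level sets of $\varrho$. The Levi form may change signature, and it may vanish on an arbitrary set.

\subsection{The strong maximal function}

Let $\D$ be as in Theorem~\ref{thm:main}, and consider the plates
$$
\Pi_{r,h}(x)=\{x+v+w\colon v\in\D_x,\ |v|<r,\ w\perp\D_x,\ |w|<h\},\qquad0<h\le r<\frac c{2L}.
$$
Each $y\in\Pi_{r,h}(x)$ lies in the ball $B(x+v,2h)$ for all $v$ in a disc of radius $h$ contained in $\{v\in\D_x\colon|v|<2r\}$. By Fubini's theorem,
$$
\sup_{r,h}\ \fint_{\Pi_{r,h}(x)}|f|\le C(N)\,\M(Mf)(x),
$$
where $M$ is the Hardy--Littlewood maximal operator on $\R^N$. So the left side is of weak type $(2,2)$, and is bounded on $L^p$ for $p>2$. This is the strong maximal function of \cite{SY}, without the restriction $h\ge r^2$.

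\subsection{Distributions invariant under vertical translations}

Let $u$ be a Borel map from $\R^k$ into a set of $m\times k$ matrices, any two of which satisfy \eqref{eq:transmat}. The graphs $\gamma_{(s,z)}(t)=z+u(s)(t-s)$ satisfy (A1) trivially, and they satisfy (A2) as in the proof of Theorem~\ref{thm:main}. These hypotheses are unchanged by dilations. So Theorem~\ref{thm:graphs}, used with the translated grids, shows that
$$
\sup_{0<r<\infty}\ \fint_{|t|<r}\big|f\big(s+t,\,z+u(s)t\big)\big|\,dt
$$
is of weak type $(2,2)$. No regularity or boundedness of $u$ is needed, and there is no restriction on the radii. For instance, for every Borel function $u\colon\C\to\C$, the operator
$$
f\longmapsto\sup_{r>0}\ \fint_{|\zeta|<r}\big|f\big(z_1+\zeta,\,z_2+u(z_1)\zeta\big)\big|\,dA(\zeta)
$$
maps $L^2(\C^2)$ to $L^{2,\infty}(\C^2)$, with a bound independent of $u$.

\end{document}
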